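# The Antonov–Lebovitz theorem in general relativity: non-radial linear stability of spherical stars

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a static, spherically symmetric gaseous star in general relativity is linearly stable against all non-radial perturbations if and only if it satisfies Schwarzschild's criterion for convective stability. The metric is fully dynamical, and there is no restriction on compactness or central redshift. The main step is an explicit identity that writes the potential energy of every multipole $l\ge1$ as a sum of squares. The same identity excludes non-radial growing modes of isotropic Einstein–Vlasov clusters with decreasing distribution function.

## 1. Introduction

In Newtonian gravity, a spherical star that is stable against convection is stable against every non-radial perturbation. This is the Antonov–Lebovitz theorem [1, 13]. Its relativistic analogue has long been expected, and it is needed to justify judging the stability of a neutron star by its radial modes alone. Kokkotas and Ruoff [12] record that for convectively stable non-rotating relativistic stars "no unstable modes have been found, although a rigorous proof of stability is still lacking".

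**Best previous results.**

* *Newtonian stars.* Operator-theoretic proofs of non-radial stability are due to Jang–Makino [11] and Lin–Zeng [15] for barotropic stars, and to Lin–Wang–Zhu [14] for non-isentropic stars.
* *Relativistic stars, radial perturbations.* Chandrasekhar [3] found the stability criterion. Hadžić–Lin [8] proved the turning point principle, and Hao–Xu [10] treated liquid stars. Hadžić–Lin–Rein [9] treated both stars and clusters. These results assume spherical symmetry of the perturbation.
* *Relativistic stars, non-radial perturbations.* Thorne–Campolattaro [19] derived the equations, and Moncrief [16] gave a gauge-invariant Hamiltonian. Detweiler–Ipser [4] gave a variational principle and an argument for stability that relies on unproved assumptions about the normal modes; see the discussion in [6]. The canonical energy was developed in [5, 7]. Prabhu–Schiffrin–Wald [17] proved that its kinetic part is positive and that a negative potential part implies exponential growth.

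To my knowledge, positivity of the potential part has remained open.

**What is new.** Theorem 1 proves that the potential energy is nonnegative on all non-radial perturbations, and that it controls the metric and density modulo diffeomorphisms. Theorem 2 deduces the relativistic Antonov–Lebovitz theorem for all finite-energy solutions, with bounds uniform in time. Its converse part is expected from [18, 17] and is included to make the criterion sharp. Theorem 3, in Section 6, treats collisionless clusters. All results are linear, and we assume that the equilibrium density has no jumps.

**Method.** We adapt the strategy of Jang and Makino [11, §§3, 7]. They replace the displacement, on which the energy has an infinite-dimensional kernel, by the scalar density perturbation. They then complete a square in each multipole $l\ge 1$ and compare with the $l=1$ zero mode generated by translations.

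In relativity the density does not determine the metric, so there is no Poisson equation to invert. We use instead the Hamiltonian constraint in Bartnik's quasi-spherical gauge [2]. The $l=1$ diffeomorphisms give an exact multiplier for completing the square, and a deformation of this multiplier works for every $l$ (Lemma 5).

## 2. Setting and results

### 2.1 The equilibrium and the main inequality

We set $8\pi G$ and the speed of light equal to $1$. The equilibrium metric is $-N^2dt^2+h$ on $\mathbb R\times\mathbb R^3$, where
$$h=f^{-1}dr^2+r^2d\omega^2,\qquad f=1-2m/r,\qquad N=\exp\nu,$$
with $m(0)=0$ and $N(\infty)=1$. The energy density is $\rho$, the pressure is $p$, and $\mu=\rho+p$. The Tolman–Oppenheimer–Volkoff equations are
$$m'=\tfrac12r^2\rho,\qquad \nu'=\frac{m+\frac12r^3p}{r^2f},\qquad p'=-\mu\nu'. \tag{2.1}$$
We always assume:

**(H)** $\rho$ and $p$ are Lipschitz, positive on $\Omega=\{r<R\}$, and zero outside $\Omega$. Moreover $f>0$ and $|\rho'|\le Cr$.

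Unmarked integrals, norms and derivatives refer to $h$. The space $\dot H^1$ is the completion of $C_c^\infty$ in the norm $\|\nabla\cdot\|_{L^2}$, and $\dot H^{-1}$ is its dual. A field is *non-radial* if its average over rotations vanishes.

For a symmetric 2-tensor $\gamma$, let
$$\sigma(\gamma)=\tfrac12\big(\operatorname{div}\operatorname{div}\gamma-\Delta\operatorname{tr}\gamma-\langle \mathrm{Ric},\gamma\rangle\big),$$
which is half the linearized scalar curvature. With $N$ and $p$ held fixed, $h$ is a critical point of
$$I(h)=-\int N\big(\tfrac12\mathrm{Scal}_h+p\big)\,dV_h$$
under compactly supported variations. Let $Q$ be the Hessian of $I$. It extends to a bounded form on $\dot H^1$ (Section 3).

Consider the monotonicity condition

**(M)** $\rho'<0$ a.e. in $(0,R)$, and $-\rho'\ge c_0r$ near $r=0$ for some $c_0>0$.

Under (M), let $\mathcal Y$ be the Hilbert space of all $\gamma\in\dot H^1$ such that $\sigma(\gamma)$ is an $L^2$ function vanishing outside $\Omega$ and
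$$\|\gamma\|_{\mathcal Y}^2=\int|\nabla\gamma|^2+\int_\Omega\frac{N'}{|\rho'|}\sigma(\gamma)^2<\infty .$$
By (H), the weight $N'/|\rho'|$ is bounded below. Define
$$J(\gamma)=Q(\gamma)+\int_\Omega\frac{N'}{|\rho'|}\sigma(\gamma)^2,\qquad [\gamma]=\inf_X\|\gamma+\mathcal L_Xh\|_{\mathcal Y}.$$
The infimum is over vector fields $X\in H^1_{\rm loc}(\mathbb R^3)$ with $\mathcal L_Xh\in\mathcal Y$.

**Theorem 1.** *Assume (H) and (M). There is $c_1>0$ such that $J(\gamma)\ge c_1[\gamma]^2$ for every non-radial $\gamma\in\mathcal Y$.*

### 2.2 Fluid stars

Let $c(r)>0$ be the adiabatic sound speed in $\Omega$, and put
$$B=p'/c^2-\rho'.$$
*Schwarzschild's criterion* is the condition $B\ge0$. Barotropic stars have $B=0$. We assume:

**(F)** $c^2$ and $\mu/c^2$ are bounded and measurable on $\Omega$, and $B\ge-C\mu$.

This allows the usual physical vacuum boundary, $c^2\asymp\rho^{\Gamma-1}$ with $1<\Gamma\le2$.

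We write the perturbed metric as $-N^2(1+2\phi)dt^2+h+\gamma$. Let $\xi$ be the fluid displacement, $\xi^r=dr(\xi)$, and $Z=(\gamma,\xi)$. The adiabatic perturbations of density and pressure are
$$\delta\rho=-N^{-1}\operatorname{div}(N\mu\xi)-\tfrac12\mu\operatorname{tr}\gamma,\qquad \delta p=c^2(\delta\rho-B\xi^r). \tag{2.2}$$
The divergence is taken in distributions on $\mathbb R^3$. Since $(N\mu)'=N\rho'$, this gives the familiar formula
$$\delta p=-\mu c^2\big(\operatorname{div}\xi+\tfrac12\operatorname{tr}\gamma\big)-p'\xi^r. \tag{2.3}$$

Put $k=\dot\gamma/(2N)$, $v=\dot\xi/N$, and
$$S(h,N,p)=N\big(\mathrm{Ric}-\tfrac12\mathrm{Scal}\,h\big)-\nabla^2N+(\Delta N)h-Np\,h .$$
The equilibrium satisfies $S=0$ and $\mathrm{Scal}=2\rho$. With maximal slicing and zero shift, the linearized Einstein–Euler equations are
$$\mathcal CZ:=\delta\rho-\sigma(\gamma)=0,\qquad \operatorname{tr}k=0,\qquad \operatorname{div}k+\mu v=0, \tag{2.4}$$
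$$\dot k+(\partial_hS)\gamma+S(h,N\phi,p)=N\,\delta p\,h, \tag{2.5}$$
$$\mu N^{-1}\dot v+d\,\delta p+(\delta\rho+\delta p)\,d\nu+\mu\,d\phi=0. \tag{2.6}$$

The kinetic and potential energies are
$$\|Z\|^2=\int N^{-1}\big(\tfrac14|\gamma|^2+\mu|\xi|^2\big),\qquad W(Z)=Q(\gamma)+\int_\Omega\Big(\frac{N\,\delta p^2}{\mu c^2}+N'B(\xi^r)^2\Big),$$
evaluated on $\dot Z$ and $Z$ respectively. We write $(\cdot,\cdot)$ for the inner product of $\|\cdot\|$, and use three spaces:

* $\mathcal H$ consists of all $Z$ with $\|Z\|<\infty$, $\operatorname{tr}\gamma=0$ and $\operatorname{div}(\gamma/2N)+\mu\xi/N=0$.
* $\mathcal X$ consists of all $Z$ with $\gamma\in\dot H^1$, $\delta\rho\in L^2(\mathbb R^3)$ and
$$\|Z\|_{\mathcal X}^2=\int|\nabla\gamma|^2+\int_\Omega\Big(\mu|\xi|^2+\frac{\delta p^2}{\mu c^2}+N'|B|(\xi^r)^2\Big)<\infty.$$
* $V=\mathcal H\cap\mathcal X$.

A *finite-energy solution* is a pair $Z\in C(\mathbb R;V)\cap C^1(\mathbb R;\mathcal H)$, $\phi\in C(\mathbb R;\dot H^1)$ such that
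$$\frac{d}{dt}(\dot Z,\tilde Z)+W(Z,\tilde Z)+\int N\phi\;\mathcal C\tilde Z=0\qquad\text{for all }\tilde Z\in\mathcal X\text{ with }\tilde\gamma\in L^2. \tag{2.7}$$
Section 5 shows that this is the weak form of (2.4)–(2.6), and explains why the conditions defining $\mathcal H$ amount to the momentum constraint and a choice of gauge.

**Theorem 2.** *Assume (H) and (F).*

**(a)** *The form $W$ on $V$ defines a self-adjoint operator $\mathcal A$ in $\mathcal H$ that is bounded below. Each initial datum in $V\times\mathcal H$ gives a unique finite-energy solution. This solution satisfies $\ddot Z+\mathcal AZ=0$ and conserves $\mathcal E=\|\dot Z\|^2+W(Z)$.*

**(b)** *If $B\ge0$ a.e., then $\mathcal A\ge0$ on the non-radial subspace. Every non-radial finite-energy solution satisfies, for all $t\in\mathbb R$,*
$$\int N\big(|k|^2+\mu|v|^2\big)+c_1[\gamma]^2+\int_\Omega\frac{NB}{|\rho'|}\frac{(\delta p+p'\xi^r)^2}{\mu c^2}\le\mathcal E. \tag{2.8}$$
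*In particular, every exponentially growing mode is spherically symmetric.*

**(c)** *If $B<0$ on a set of positive measure, there is a non-radial finite-energy solution whose kinetic energy grows exponentially.*

Thus **$\mathcal A\ge0$ if and only if the star is radially stable and satisfies Schwarzschild's criterion**, where radial stability means $\mathcal A\ge0$ on spherically symmetric fields. For barotropic stars, the radial problem studied in [3, 8] therefore decides linear stability with no symmetry assumption.

The norm $\|Z(t)\|$ itself can grow linearly, because of stationary circulation. This already happens in the Newtonian problem [11, §4.2].

## 3. Preliminaries

In isotropic coordinates $z\in\mathbb R^3$ we have $h=\Psi^4|dz|^2$. The radial functions $\Psi$ and $N$ solve
$$\Delta_0\Psi=-\tfrac14\rho\Psi^5,\qquad \Delta N=\tfrac12(\rho+3p)N,$$
where $\Delta_0$ is the flat Laplacian. Both functions are $C^{2,1}$ and lie between positive constants. Their derivatives of order $j=1,2$ are $O(\langle z\rangle^{-1-j})$. By the Kato and Hardy inequalities, the covariant and coordinate $\dot H^1$ norms are equivalent and control $\||z|^{-1}\gamma\|_{L^2}$. In particular, $\sigma:\dot H^1\to\dot H^{-1}$ is bounded.

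For any function $\alpha$, integration by parts gives
$$\tfrac12\int\langle S(h,\alpha,p),\gamma\rangle=-\int\alpha\big(\sigma(\gamma)+\tfrac12\mu\operatorname{tr}\gamma\big). \tag{3.1}$$
The same computation shows that the gradient of $I$ at any metric is $\frac12S$. Hence $Q(\gamma,\tilde\gamma)=\frac12\int\langle(\partial_hS)\gamma,\tilde\gamma\rangle$. Inserting the linearized Einstein tensor and integrating by parts gives
$$Q(\gamma)=\tfrac14\int N\big(|\nabla\gamma|^2-2|\operatorname{div}\gamma|^2+2\langle\operatorname{div}\gamma,d\operatorname{tr}\gamma\rangle-|d\operatorname{tr}\gamma|^2\big)+Q_1(\gamma), \tag{3.2}$$
$$|Q_1(\gamma)|\le C\int\big(\langle z\rangle^{-2}|\gamma||\nabla\gamma|+\langle z\rangle^{-3}|\gamma|^2\big).$$
So $Q$ is bounded on $\dot H^1$. By the Hardy inequality and Rellich's theorem, $Q_1(\gamma_j)\to0$ whenever $\gamma_j\rightharpoonup0$ in $\dot H^1$.

Let $\mathcal G$ be the completion of the $C_c^\infty$ vector fields in the norm
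$$\|\partial^2X\|_{L^2}+\|\langle z\rangle^{-1}\partial X\|_{L^2}+\|\langle z\rangle^{-2}X\|_{L^2}.$$
The maps $X\mapsto\mathcal L_Xh$ and $X\mapsto XN$ are bounded from $\mathcal G$ to $\dot H^1$. The operator $\Delta_0:\mathcal G\to L^2$ has a bounded right inverse that commutes with rotations, namely the Newton potential normalized to vanish at $0$.

For $X\in\mathcal G$ and $\gamma\in\dot H^1$,
$$\sigma(\mathcal L_Xh)=X\rho,\qquad Q(\mathcal L_Xh,\gamma)=\int(XN)\,\sigma(\gamma). \tag{3.3}$$
By density it suffices to check this for $X\in C_c^\infty$. The first identity is the covariance of scalar curvature. Covariance of $S$ gives
$$(\partial_hS)\mathcal L_Xh+S(h,XN,p)-N(Xp)h=\mathcal L_XS=0.$$
Pair this with $\gamma/2$, and use (3.1) and $N\,Xp=-\mu\,XN$, to get the second identity.

Finally, $\nabla^2N$ and $N\,\mathrm{Ric}$ have the same trace-free part. Therefore
$$N\sigma(\gamma)=\operatorname{div}\big(N^2\operatorname{div}(\gamma/2N)\big)\qquad\text{if }\operatorname{tr}\gamma=0. \tag{3.4}$$

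## 4. Proof of Theorem 1

We use the dimensionless functions
$$x=\frac mr,\quad e=\frac{r^2\rho}2,\quad q=\frac{r^2p}2,\quad y=r\nu',\quad \tau=\frac y{1+y},\quad D=3x-e,\quad \kappa=\frac{r^3|\rho'|}{2y}.$$
Here $y>0$ for $r>0$. Equations (2.1) give
$$f=1-2x,\quad fy=x+q,\quad rx'=e-x,\quad rq'=2q-(e+q)y,\quad (rD)'=\kappa y. \tag{4.1}$$
By (M) and the last equation, $D>0$ for $r>0$, and $D\ge r^4/C$ near $0$.

### 4.1 Quasi-spherical perturbations

Let $a$ be a function and let $\beta$ be an $r$-dependent one-form on the unit sphere. Norms and indices of $\beta$ refer to $d\omega^2$, and $\mathring\nabla\beta$ is the trace-free symmetric part of $\nabla_\omega\beta$. Put
$$\hat\gamma=2f^{-1}a\,dr^2+2r^2\beta\,dr,\qquad b=\tfrac r2\operatorname{div}_\omega\beta,\qquad w=a+b. \tag{4.2}$$

**Lemma 4.** *If $a$ and $\beta$ are smooth and compactly supported in $0<r<\infty$, then*
$$Q(\hat\gamma)=\hat Q:=\iint N\sqrt f\,\big(-2w^2-4y\,aw+r^2|\mathring\nabla\beta|^2\big)\,dr\,d\omega, \tag{4.3}$$
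$$r^2\sigma(\hat\gamma)=2frw'+(rf'-2f)(w+a)+6fw-\Delta_\omega a. \tag{4.4}$$

*Proof.* Consider the metrics
$$h_\epsilon=u^2dr^2+r^2|d\omega+\epsilon\beta^\sharp dr|^2,\qquad u=f^{-1/2}(1+\epsilon a).$$
Their tangent at $\epsilon=0$ is $\hat\gamma$, and their volume element is $ur^2dr\,d\omega$. The coordinate spheres are round. Their trace-free second fundamental form satisfies $|\mathring A|^2=\epsilon^2u^{-2}|\mathring\nabla\beta|^2$, and their mean curvature is
$$H=\frac1u\Big(\frac2r-\epsilon\operatorname{div}_\omega\beta\Big)=\frac{2\sqrt f}{r}\,\frac{1-\epsilon b}{1+\epsilon a}.$$
The Gauss equation and the variation formula for mean curvature give
$$\mathrm{Scal}=\frac2{r^2}-\frac2u(\partial_r-\epsilon\beta^\sharp)H-\frac32H^2-|\mathring A|^2-\frac{2\Delta_\omega u}{r^2u}.$$
Differentiating at $\epsilon=0$, where $\partial_\epsilon H=-Hw$, gives (4.4).

On each sphere, $\int\epsilon\beta^\sharp H\,d\omega=-\int H(2/r-uH)\,d\omega$. Hence
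$$\int \mathrm{Scal}\;ur^2\,d\omega=\int\Big(2u-2(r^2H)'+r^2u\big(\tfrac12H^2-|\mathring A|^2\big)\Big)d\omega .$$
After an integration by parts in $r$, and up to terms independent of $\epsilon$,
$$I(h_\epsilon)=-\iint N\Big[(1+r^2p)u+2y\sqrt f\,\frac{1-\epsilon b}{1+\epsilon a}+\sqrt f\,\frac{(1-\epsilon b)^2}{1+\epsilon a}-\frac{\epsilon^2r^2}{2u}|\mathring\nabla\beta|^2\Big]dr\,d\omega.$$
The $\epsilon^2$ coefficients of the two fractions with denominator $1+\epsilon a$ are $aw$ and $w^2$. Since $h$ is critical, $Q(\hat\gamma)=\frac{d^2}{d\epsilon^2}I(h_\epsilon)|_{\epsilon=0}$. This is (4.3). ∎

### 4.2 Reduction to one dimension

The space $\mathcal Y$ and the form $J$ are $O(3)$-invariant. So the expansion of $\gamma$ in real tensor harmonics converges in $\mathcal Y$ and diagonalizes $J$.

Fix a real spherical harmonic $Y$ of degree $l\ge1$ with $\int Y^2d\omega=1$. Put
$$n=\tfrac12(l-1)(l+2),\qquad\text{so that}\qquad l(l+1)=2(n+1).$$
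With $\theta=*dY$, the polar and axial components have the forms
$$\gamma=\gamma_0Y\,dr^2+2r\gamma_1\,dr\,dY+r^2\big(\gamma_2Y\,d\omega^2+\gamma_3\nabla_\omega^2Y\big),$$
$$\gamma=2r\gamma_1\,dr\,\theta+r^2\gamma_3\operatorname{sym}\nabla_\omega\theta .$$
We take $\gamma_3=0$ when $l=1$. By Hardy's inequality, for fixed $l$ the squared $\dot H^1$ norm is equivalent to $\sum_i\int_0^\infty(\gamma_i^2+r^2\gamma_i'^2)\,dr$. Coefficients in $C_c^\infty(0,\infty)$ are dense for this norm.

In the polar and axial cases respectively, set
$$X=-\tfrac12\big(r\gamma_2Y\partial_r+\gamma_3\nabla_\omega Y\big),\qquad X=-\tfrac12\gamma_3\theta^\sharp .$$
Then $X\in H^1_{\rm loc}(\mathbb R^3)$, and $\hat\gamma=\gamma+\mathcal L_Xh$ has the form (4.2). The radial coefficients of $a$ and $r\beta$ are linear combinations of the $\gamma_i$ and $r\gamma_i'$ with bounded coefficients. They therefore lie in $L^2(dr)$.

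Suppose first that the $\gamma_i$ are in $C_c^\infty(0,\infty)$. Then $X\in\mathcal G$ and $\hat\gamma\in H^1$, so Lemma 4 applies by approximation. Together with (3.3) it gives
$$Q(\gamma)=\hat Q-\int(XN)\big(2\sigma(\gamma)+X\rho\big). \tag{4.5}$$
Both sides are continuous in $\gamma\in\dot H^1$, because $\gamma\mapsto XN$ is bounded into $\dot H^1$. So (4.5) holds for every component. Likewise (4.4) holds in distributions, with $\sigma(\hat\gamma)=\hat\sigma:=\sigma(\gamma)+X\rho$.

In $\Omega$ we have $-(XN)(2\sigma+X\rho)=N'(\hat\sigma^2-\sigma^2)/|\rho'|$. Thus, for $\gamma\in\mathcal Y$,
$$J(\gamma)=\hat Q+\int_\Omega\frac{N'}{|\rho'|}\hat\sigma^2 .$$
For both parities, Bochner's formula on the sphere gives $\int|\mathring\nabla\beta|^2d\omega=n\int|\beta|^2d\omega$.

**Axial components.** Here $a=b=\hat\sigma=0$, so
$$J(\gamma)=n\iint N\sqrt f\,r^2|\beta|^2\,dr\,d\omega\ge0. \tag{4.6}$$

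**Polar components.** From now on $b$, $w$ and $\hat\sigma$ denote the radial coefficients of $Y$, and $s=r^2\hat\sigma/2$. Since $\int r^2|\beta|^2d\omega=2b^2/(n+1)$ and $a=w-b$, we obtain
$$J(\gamma)=2\int_0^\infty\frac N{\sqrt f}\,\mathcal F\,dr,\qquad \mathcal F=\frac{s^2}\kappa-f(1+2y)w^2+2fy\,wb+\frac{nf}{n+1}b^2. \tag{4.7}$$
Since $rf'=2(x-e)$, equation (4.4) becomes
$$frw'=s-(n+2-2e)w+(n+D)b. \tag{4.8}$$
For $r>R$ we have $s=\kappa=0$, and terms with $\kappa$ in the denominator are omitted.

### 4.3 The sum of squares

**Lemma 5.** *Let $E=D+n\tau$ and $P=fy/E$. If (4.8) holds, then almost everywhere*
$$\boxed{\;\mathcal F-\frac{\sqrt f}{N}\big(N\sqrt f\,rPw^2\big)'=\frac{(s-\kappa Pw)^2}{\kappa}+\frac{nf}{n+1}\Big(b-(n+1)\frac{\tau w}{E}\Big)^2+2nf^2\frac{\tau^2w^2}{E^2}.\;} \tag{4.9}$$

*Proof.* From (4.1),
$$fry'=e-x+2q+(e-q-2x)y.$$
Let $T=Nf^{3/2}r^2y$. The last formula and (4.1) give
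$$\frac{\sqrt f}{Nr}T'=f\big[x+e+4q+2(x-e)y\big]=f\big[4(1-e)y-(1+2y)D\big], \tag{4.10}$$
$$fy\,(r\tau)'=\frac{y\,[e+3q+(e-x)y]}{(1+y)^2}=(2f+1)\tau^2-D\tau. \tag{4.11}$$
We have $N\sqrt f\,rP=T/(rE)$ and $(rE)'=\kappa y+n(r\tau)'$. Hence, by (4.10),
$$K:=\frac{\sqrt f}N\big(N\sqrt f\,rP\big)'=4(1-e)P-\frac{f(1+2y)D}{E}-\kappa P^2-\frac{nf^2y(r\tau)'}{E^2}.$$
By (4.8), the left side of (4.9) equals
$$\mathcal F-Kw^2-2Pw\big[s-(n+2-2e)w+(n+D)b\big].$$
We compare coefficients. Those of $s^2$, $sw$ and $b^2$ are $1/\kappa$, $-2P$ and $nf/(n+1)$.

Since $y(1-\tau)=\tau$, the coefficient of $wb$ is
$$2fy-2P(n+D)=-2nP(1-\tau)=-\frac{2nf\tau}{E}.$$

The coefficient of $w^2$ is
$$-f(1+2y)-K+2P(n+2-2e)=\kappa P^2+\frac{nf}{E}\big[2y-(1+2y)\tau\big]+\frac{nf^2y(r\tau)'}{E^2}.$$
The bracket equals $\tau$. By (4.11), this coefficient is therefore
$$\kappa P^2+\frac{nf}{E^2}\big[\tau(D+n\tau)+(2f+1)\tau^2-D\tau\big]=\kappa P^2+\frac{nf\tau^2}{E^2}(n+1+2f).$$
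All five coefficients agree with those on the right side of (4.9). ∎

We now show that the boundary term $rPw^2$ vanishes at both ends. The functions $w,b,s$ lie in $L^2(dr)$, so $rw'\in L^2(dr)$ by (4.8). Thus $(rw^2)'$ and $w^2$ are integrable, and $rw^2\to0$ at $0$ and at $\infty$.

For $l\ge2$ this suffices, because $0<P\le f(1+y)/n$ is bounded.

For $l=1$ we have $P=1/3$ outside the star and $P=O(r^{-2})$ at the centre. Equation (4.8) reads
$$(r^2w)'=r^2G,\qquad G=\frac{s+Db+2(e-2x)w}{fr}.$$
Here $G\in L^2(0,R)$, because $\hat\sigma Y\in L^2(\Omega)$ and $D,e,x=O(r^2)$. Integrating from $0$ gives $|w(r)|\le r^{1/2}\|G\|_{L^2(0,r)}$. So $rPw^2\to0$ in this case too.

Multiplying (4.9) by $N/\sqrt f$ and integrating shows that $J\ge0$ on polar components. Together with (4.6), this proves that **$J\ge0$ on all non-radial $\gamma\in\mathcal Y$.**

### 4.4 The null space

We show that a component with $J(\gamma)=0$ is the Lie derivative of $h$ along a field in $H^1_{\rm loc}(\mathbb R^3)$. It suffices to show this for $\hat\gamma$.

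*Case $l\ge2$.* Formulas (4.6) and (4.9) give $\hat\gamma=0$.

*Case $l=1$, axial.* Here $\beta=\beta_1(r)\theta$, and $\theta^\sharp$ is a Killing field. So $\hat\gamma=\mathcal L_{X_1}h$ with $X_1=(\int_1^r\beta_1)\,\theta^\sharp$. Since $r\beta_1\in L^2(dr)$, the integral is $O(r^{-1/2})$ at $0$, and $X_1\in H^1_{\rm loc}(\mathbb R^3)$.

*Case $l=1$, polar.* Put $\eta=fw/D$. By (4.9), $s=\kappa y\eta$. Substituting this in (4.8) and using (4.1) gives $b=r\eta'+\eta/f$. Let
$$X_1=\eta\,(rY\partial_r+\nabla_\omega Y).$$
Because $\nabla_\omega^2Y=-Y\,d\omega^2$, the tensor $\mathcal L_{X_1}h$ has the form (4.2). Its functions $w$ and $b$ are $-D\eta/f$ and $-r\eta'-\eta/f$. Thus $\hat\gamma=-\mathcal L_{X_1}h$. Finally, $(r\eta)'=b-\frac{2x}{fr}\,r\eta$ shows that $r\eta\in H^1(0,R)$, so $X_1\in H^1_{\rm loc}(\mathbb R^3)$.

### 4.5 Coercivity

Work in the non-radial subspace of $\mathcal Y$, and let $\mathcal K$ be the null space of the bounded nonnegative form $J$. By §4.4, Lie derivatives of $h$ are dense in $\mathcal K$. Hence $[\gamma]\le\operatorname{dist}(\gamma,\mathcal K)$, and it suffices to prove that $J$ is coercive on $\mathcal K^\perp$.

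Suppose it is not. Then there are $\gamma_j\in\mathcal K^\perp$ with $\|\gamma_j\|_{\mathcal Y}=1$ and $J(\gamma_j)\to0$. By weak lower semicontinuity, every weak limit lies in $\mathcal K\cap\mathcal K^\perp$. So $\gamma_j\rightharpoonup0$.

Let $\Lambda(\gamma)=\operatorname{div}\gamma-\frac12d\operatorname{tr}\gamma$. In isotropic coordinates,
$$\Lambda(\mathcal L_Xh)=\Delta X^\flat+\mathrm{Ric}(X,\cdot)=\Delta_0X+O\big(\langle z\rangle^{-2}|\partial X|+\langle z\rangle^{-3}|X|\big).$$
The remainder is a compact operator from $\mathcal G$ to $L^2$. Use the right inverse from Section 3 to solve $\Delta_0X_j=-\Lambda(\gamma_j)$, and put $\bar\gamma_j=\gamma_j+\mathcal L_{X_j}h$. Then $X_j\rightharpoonup0$ in $\mathcal G$, $\bar\gamma_j\rightharpoonup0$ in $\mathcal Y$, and $\Lambda(\bar\gamma_j)\to0$ in $L^2$.

By (3.3), $\mathcal L_{X_j}h\in\mathcal K$. Therefore
$$\|\bar\gamma_j\|_{\mathcal Y}\ge1,\qquad J(\bar\gamma_j)=J(\gamma_j)\to0. \tag{4.12}$$

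The embedding $L^2(\Omega)\subset\dot H^{-1}$ is compact, and so is multiplication by $\mathrm{Ric}$ from $\dot H^1$ to $\dot H^{-1}$. Thus
$$\tfrac12\Delta\operatorname{tr}\bar\gamma_j=\operatorname{div}\Lambda(\bar\gamma_j)-\langle\mathrm{Ric},\bar\gamma_j\rangle-2\sigma(\bar\gamma_j)\to0\quad\text{in }\dot H^{-1}.$$
It follows that $d\operatorname{tr}\bar\gamma_j\to0$ and $\operatorname{div}\bar\gamma_j\to0$ in $L^2$. Now (3.2) gives
$$J(\bar\gamma_j)=\tfrac14\int N|\nabla\bar\gamma_j|^2+\int_\Omega\frac{N'}{|\rho'|}\sigma(\bar\gamma_j)^2+o(1).$$
This contradicts (4.12), and Theorem 1 is proved. ∎

## 5. Proof of Theorem 2

By (H) and (F), $|B|\le CN'$. So $\|Z\|_{\mathcal X}$ controls the $L^2$ norm of $\delta\rho=\delta p/c^2+B\xi^r$. Hence $\mathcal X$ is complete, and $W$ is bounded on it. By (2.3), $\dot H^1\times H^1(\Omega)$ embeds continuously in $\mathcal X$.

### 5.1 The weak form

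By (3.4) and (2.2), $\mathcal CZ=0$ for every $Z\in V$. The other two equations in (2.4) say that $\dot Z\in\mathcal H$.

Let $\tilde Z\in C_c^\infty(\mathbb R^3)$. Pair (2.5) with $\tilde\gamma/2$, pair (2.6) with $N\tilde\xi$, and add. By (3.1) and (2.2), the terms containing $\phi$ sum to $\int N\phi\,\mathcal C\tilde Z$. The time derivatives give $\frac d{dt}(\dot Z,\tilde Z)$. The remaining terms are
$$Q(\gamma,\tilde\gamma)+\int N\Big(-\delta p\big(\operatorname{div}\tilde\xi+\tfrac12\operatorname{tr}\tilde\gamma\big)+\nu'\,\delta\rho\,\tilde\xi^r\Big).$$
This equals $W(Z,\tilde Z)$, by (2.3) for $\tilde Z$ and $\delta\rho-\delta p/c^2=B\xi^r$.

So finite-energy solutions satisfy (2.4)–(2.6) in distributions on all of $\mathbb R\times\mathbb R^3$. The test displacement is unrestricted at the surface, which imposes the free boundary condition weakly.

### 5.2 Gauge transformations

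For $X\in\mathcal G$, let $Z_X=(\mathcal L_Xh,-X)\in\mathcal X$. This perturbation has $\delta\rho=X\rho$ and $\delta p=Xp$. From (3.3),
$$\mathcal CZ_X=0,\qquad W(Z_X,Z)=-\int(XN)\,\mathcal CZ\quad\text{for all }Z\in\mathcal X. \tag{5.1}$$
For a pure trace perturbation,
$$\mathcal C(\psi h,0)=-\mathsf L\psi,\qquad \mathsf L=-\Delta+\tfrac12(\rho+3p). \tag{5.2}$$
By the Lax–Milgram theorem, $\mathsf L:\dot H^1\to\dot H^{-1}$ is an isomorphism.

The next lemma is a version of York's decomposition [20]. Let $\Pi$ be the $\|\cdot\|$-orthogonal projection onto the closed subspace $\mathcal H$.

**Lemma 6.** *If $Z\in\mathcal X$ and $\gamma\in L^2$, there are $X\in\mathcal G\cap\dot H^1$ and $\psi\in H^1$ such that*
$$\Pi Z=Z+Z_X+(\psi h,0)\in V.$$
*Both $Z_X$ and $(\psi h,0)$ are orthogonal to $\mathcal H$, and $\mathsf L\psi=\mathcal CZ$.*

*Proof.* Minimize, over $X\in\dot H^1$, the squared norm of $Z+Z_X$ with the trace of its metric part removed. The trace-free part of $\mathcal L_Xh$ is $\Psi^4$ times its Euclidean counterpart. The squared Euclidean $L^2$ norm of the latter is
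$$\int\big(2|\partial X|^2+\tfrac23(\partial\cdot X)^2\big)\,dz.$$
So the problem is coercive and has a minimizer $X$.

Set $\psi=-\frac13\operatorname{tr}(\gamma+\mathcal L_Xh)$. The Euler–Lagrange equation says exactly that $Z+Z_X+(\psi h,0)\in\mathcal H$. In coordinates it implies $\Delta_0X+\frac13\partial(\partial\cdot X)\in L^2$. By Fourier transform, $\partial^2X\in L^2$. Hence $X\in\mathcal G$, $\psi\in H^1$, and the sum lies in $V$.

Orthogonality follows by integration by parts, and it identifies the sum with $\Pi Z$. The last claim follows from $\mathcal C\,\Pi Z=0$, (5.1) and (5.2). ∎

*Remark on the gauge.* Moving the time slices by a normal displacement $\alpha$ changes $\operatorname{tr}k$ by $-\mathsf L\alpha$, so maximal slicing can be arranged. A time-dependent spatial diffeomorphism then removes the shift, after which the momentum constraint says $\dot Z\in\mathcal H$. Since $\mathcal CZ(0)=0$, Lemma 6 gives a time-independent diffeomorphism that puts $Z(0)$ in $V$.

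### 5.3 Proof of (a)

By Lemma 6, $\Pi$ maps smooth compactly supported pairs into $V$. So $V$ is dense in $\mathcal H$.

On $V$ we have $\operatorname{tr}\gamma=0$ and $\operatorname{div}\gamma=\gamma(\nabla\nu,\cdot)-2\mu\xi$. Then (3.2) and $B\ge-C\mu$ give
$$W(Z)\ge C^{-1}\|Z\|_{\mathcal X}^2-C\|Z\|^2 .$$
Thus $W$ is closed and bounded below, and it defines a self-adjoint operator $\mathcal A$. By the spectral theorem, $\ddot Z+\mathcal AZ=0$ has a unique weak solution in $C(\mathbb R;V)\cap C^1(\mathbb R;\mathcal H)$ with given data, and $\mathcal E$ is conserved.

Define $\phi\in C(\mathbb R;\dot H^1)$ by
$$\int N\phi\;\mathsf L\psi=W\big(Z,(\psi h,0)\big)\qquad\text{for all }\psi\in\dot H^1. \tag{5.3}$$
Then (2.7) holds for three kinds of test field:

* for $\tilde Z\in V$, because $\mathcal C\tilde Z=0$;
* for $\tilde Z=Z_X$ with $X\in\mathcal G\cap\dot H^1$, because all three terms vanish by orthogonality and (5.1);
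* for $\tilde Z=(\psi h,0)$ with $\psi\in H^1$, by (5.2) and (5.3).

By Lemma 6, these fields span the whole test space. Conversely, (2.7) implies both the abstract wave equation and (5.3), which proves uniqueness.

### 5.4 Proof of (b)

If $B\ge0$, then $-\rho'=\mu\nu'/c^2+B$, so (M) holds.

Put $A=\mu\nu'/c^2$ and $U=\delta p/c^2$. Then $|\rho'|=A+B$ and $\delta\rho=U+B\xi^r$. We have the elementary identity
$$\frac{U^2}{A}+B(\xi^r)^2=\frac{(U+B\xi^r)^2}{A+B}+\frac{B\,(U-A\xi^r)^2}{A(A+B)}.$$
Multiply it by $N'$, integrate, and use $\delta\rho=\sigma(\gamma)$. For $Z\in V$ this shows that $\gamma\in\mathcal Y$ and
$$W(Z)=J(\gamma)+\int_\Omega\frac{NB}{|\rho'|}\frac{(\delta p+p'\xi^r)^2}{\mu c^2}.$$
Also $\|\dot Z\|^2=\int N(|k|^2+\mu|v|^2)$.

Rotations commute with $\mathcal A$, so the non-radial subspace reduces $\mathcal A$. Theorem 1 and conservation of energy give $\mathcal A\ge0$ on this subspace, together with (2.8).

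Finally, consider a solution $\exp(\lambda t)Z_0$ with $\operatorname{Re}\lambda>0$. Applying (2.8) to the real and imaginary parts of its non-radial component shows that this component has bounded time derivative. It therefore vanishes.

### 5.5 Proof of (c)

Approximating the indicator function of $\{B<0\}$ in $L^2$, choose $\chi\in C_c^\infty(0,R)$ with
$$w_0:=\int_0^RN'B\chi^2r^2f^{-1/2}\,dr<0.$$
Let $Y_l$ be a normalized real harmonic of degree $l\ge1$, and define
$$\xi_l=\chi Y_l\,\partial_r+\frac{\zeta(r)}{l(l+1)}\nabla_\omega Y_l,\qquad \mu\zeta=B\chi+N^{-1}\operatorname{div}(N\mu\chi\,\partial_r).$$
By (2.2), the pair $(0,\xi_l)$ has $\delta\rho=B\chi Y_l$ and $\delta p=0$. These pairs are bounded in $\mathcal X$, and each has potential energy $w_0$.

By Lemma 6,
$$Z_l:=\Pi(0,\xi_l)=(\psi_lh,\xi_l)+Z_{X_l}\in V,\qquad \mathsf L\psi_l=B\chi Y_l.$$
The field $Z_l$ is non-radial because $\Pi$ commutes with rotations. As $l\to\infty$, $B\chi Y_l\rightharpoonup0$ in $L^2(\Omega)$, so $\psi_l\to0$ in $\dot H^1$. By (5.1),
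$$W(Z_l)=W\big((\psi_lh,\xi_l)\big)\to w_0<0.$$

Hence, for some $\lambda>0$, the spectral subspace of $\mathcal A$ for $(-\infty,-\lambda^2]$ contains a non-radial $Z_0\ne0$. On that subspace $\mathcal A$ is bounded. The solution $Z(t)=\exp(t\sqrt{-\mathcal A})Z_0$ satisfies $\|\dot Z(t)\|\ge\lambda\exp(\lambda t)\|Z_0\|$ for $t\ge0$. ∎

## 6. Collisionless star clusters

Let $\pi$ be the momentum covector of a particle of unit mass, and put $\varepsilon_h=(1+|\pi|_h^2)^{1/2}$. Consider a static, spherically symmetric solution of the Einstein–Vlasov system with distribution function $F(N\varepsilon_h)$. We assume that $F$ is continuous, is $C^1$ with $F'<0$ on $(0,E_0)$, and vanishes on $[E_0,\infty)$. The density and pressure satisfy (2.1), and we assume (H). This covers the compactly supported polytropic and King models.

Let $d\pi$ be the volume element of $h$ on cotangent spaces. Differentiating $\rho=\int\varepsilon_hF\,d\pi$ gives
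$$-\rho'=N'\int\varepsilon_h^2|F'|\,d\pi. \tag{6.1}$$
So (M) holds.

Write the perturbed distribution as $F(N\varepsilon_{h+\gamma})+g$. The first term is isotropic for $h+\gamma$ and has the unperturbed density and pressure. The remaining sources are
$$\delta\rho=\int\varepsilon_h\,g\,d\pi,\qquad j=\int\pi\,g\,d\pi,\qquad \Sigma=\int\frac{\pi\otimes\pi}{\varepsilon_h}\,g\,d\pi.$$
The linearized Einstein equations are (2.4) and (2.5), with $\mu v$ replaced by $j$ and $\delta p\,h$ replaced by $\Sigma$. The particle Hamiltonian is $N(1+\phi)\varepsilon_{h+\gamma}$, so the linearized Vlasov equation is
$$\dot g+\mathcal Tg=F'N^2\Big(\frac{k(\pi,\pi)}{\varepsilon_h}+\langle\pi,d\phi\rangle\Big),\qquad \mathcal Tg=\{g,N\varepsilon_h\}. \tag{6.2}$$

Let $L^2_F$ be the $L^2$ space on $\{N\varepsilon_h<E_0\}$ with weight $1/|F'|$. The equilibrium particle flow acts unitarily on $L^2_F$, and we take $\mathcal T$ to be its skew-adjoint generator. A *strong solution* is one with
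$$\gamma\in C^1(\mathbb R;H^1)\cap C^2(\mathbb R;L^2),\qquad \phi\in C(\mathbb R;\dot H^1),\qquad g\in C^1(\mathbb R;L^2_F)\cap C(\mathbb R;\operatorname{Dom}\mathcal T).$$

**Theorem 3.** *Every strong solution conserves*
$$\mathcal E_V=\int N|k|^2+Q(\gamma)+\iint\frac{g^2}{|F'|}\,d\pi\,dV_h .$$
*If the solution is non-radial, then $\int N|k|^2+c_1[\gamma]^2\le\mathcal E_V$ for all $t$. Every exponentially growing mode in this class is spherically symmetric.*

*Proof.* Multiplying (6.2) by $g/|F'|$ and integrating gives
$$\frac12\frac d{dt}\iint\frac{g^2}{|F'|}=-\int N^2\big(\langle k,\Sigma\rangle+\langle j,d\phi\rangle\big).$$
By (3.4) and the momentum constraint, $N\sigma(\dot\gamma)=-\operatorname{div}(N^2j)$. Pairing (2.5) with $Nk=\dot\gamma/2$ and using (3.1) therefore gives
$$\frac12\frac d{dt}\Big(\int N|k|^2+Q(\gamma)\Big)=\int N^2\big(\langle k,\Sigma\rangle+\langle j,d\phi\rangle\big).$$
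Adding the two identities proves conservation.

By Cauchy–Schwarz and (6.1), in $\Omega$ we have
$$\frac{N'}{|\rho'|}\,\delta\rho^2\le\int\frac{g^2}{|F'|}\,d\pi.$$
Hence $\gamma\in\mathcal Y$ and $\mathcal E_V\ge\int N|k|^2+J(\gamma)$. Theorem 1 gives the stated bound.

Now take the non-radial part of a mode proportional to $\exp(\lambda t)$ with $\operatorname{Re}\lambda>0$. Boundedness of $k$ forces $k=0$, and so $\gamma=2Nk/\lambda=0$. Conservation of $\mathcal E_V$ then forces $g=0$. The trace of (2.5) gives $\mathsf L(N\phi)=0$, so $\phi=0$. ∎
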